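# Complex uniform convexity, the analytic Radon–Nikodym property, and the failure of the complex Enflo–Pisier theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct three separable complex Banach spaces. The first has a 2-uniformly PL-convex norm but fails the analytic Radon–Nikodym property. The second is uniformly PL-convex but has no equivalent quasi-norm of power type. The third has the super analytic Radon–Nikodym property and an equivalent uniformly Hardy convex quasi-norm, but no equivalent uniformly PL-convex norm.

## 1. Introduction

All spaces are complex. Unmarked integrals are over the unit circle $\mathbb T$ with normalized measure. Quasi-norms are assumed uniformly continuous on bounded sets.

Following Davis, Garling and Tomczak-Jaegermann [DGT], a norm or quasi-norm is *uniformly PL-convex* if
$$\inf\Big\{\int\|x+\zeta y\|^2-1:\ \|x\|=1,\ \|y\|=\varepsilon\Big\}>0\qquad\text{for all }\varepsilon>0.$$
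For norms this is equivalent to complex uniform convexity [Di]. It is *$q$-uniformly PL-convex*, where $2\le q<\infty$, if for some $c>0$
$$(\|x\|^q+c\|y\|^q)^{1/q}\le\Big(\int\|x+\zeta y\|^\alpha\Big)^{1/\alpha}\qquad\text{for all }x,y.$$
Apart from the value of $c$, this does not depend on $\alpha\in(0,\infty)$ [DGT, Theorem 2.4], and we use $\alpha=2$. For the scalar field and $q=2$, the best constants were found by Lindenberger, Müller and Schmuckenschläger [LMS].

A stronger condition, studied by Xu [X] and by Haagerup and Pisier [HP], is *$q$-uniform Hardy convexity*. We use it in the form
$$\|f(0)\|^q+c\Big(\int\|f-f(0)\|^2\Big)^{q/2}\le\Big(\int\|f\|^2\Big)^{q/2}\tag{1}$$
for all analytic polynomials $f$.

A Banach space has the *analytic Radon–Nikodym property* (ARNP) if every bounded holomorphic function from the unit disc into it has radial limits almost everywhere. It has the *super-ARNP* if every space finitely representable in it has the ARNP. An *analytic martingale* is a martingale on $\mathbb T^{\mathbb N}$ with differences of the form $\zeta_n y_n(\zeta_1,\dots,\zeta_{n-1})$. By Edgar's theorem [Ed], the ARNP holds if and only if all $L^1$-bounded analytic martingales converge almost surely.

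### The questions and what was known

Three theorems underlie the theory of ordinary uniform convexity (see [P2]).

1. A uniformly convex space has the Radon–Nikodym property.
2. A uniformly convex space has an equivalent norm of power type (Pisier [P1]).
3. A space with the super Radon–Nikodym property, that is, a super-reflexive space, has an equivalent uniformly convex norm (Enflo [En]).

Do their complex counterparts hold? They do for Banach lattices, by [DGT] and [BuD]. Preduals of von Neumann algebras are uniformly Hardy convex and have the ARNP [HP]. For general spaces, uniform Hardy convexity implies the ARNP. Inequalities for analytic or Hardy martingales give equivalent uniformly PL-convex or Hardy convex *quasi-norms* [DGT, X]. Accounts of this theory are in [P2, §11.9] and [M].

I also recall an example of Pisier, reported in [X], that distinguishes PL-convexity from Hardy convexity, though I have not been able to check its exact statement. To my knowledge, none of the three questions had been decided for norms on general Banach spaces.

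### Results

All three answers are negative.

**Theorem A.** *There is a separable Banach space $X$ that fails the ARNP, although for some $c>0$ its norm satisfies*
$$\|x\|^2+c\|y\|^2\le\int\|x+\zeta y\|^2\qquad(x,y\in X).$$

Thus even the best possible power type does not give boundary values. In particular, $X$ has no equivalent uniformly Hardy convex quasi-norm.

**Theorem B.** *Let $0<t_n\le1$ and $t_n\to0$. There is a separable uniformly PL-convex Banach space containing a uniformly bounded analytic martingale $(F_n)$ with $\|F_n-F_{n-1}\|\ge t_n$ everywhere. For $t_n=1/\log(n+2)$, this space has no equivalent $q$-uniformly PL-convex quasi-norm for any $q<\infty$.*

**Theorem C.** *There is a separable Banach space $Y$ with the following properties.*

1. *$Y$ has no equivalent uniformly PL-convex norm.*
2. *$Y$ contains a Hilbert space $H$ such that $Y/H$ has an equivalent 2-uniformly Hardy convex norm.*
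3. *$Y$ has the super-ARNP. It has an equivalent quasi-norm that is $q$-uniformly Hardy convex, hence $q$-uniformly PL-convex, for every $q>2$.*

So "quasi-norm" cannot be replaced by "norm" in the renorming theorems of [DGT] and [X]. Moreover, admitting a uniformly PL-convex norm is not a three-space property, in contrast with the real case [ELP].

**Sources of the methods.** Our norms combine path vectors of a tree with an $\ell_p$ ball. A real version of the space $Z$ of Section 4, and a related obstruction by weakly null trees, appear in work on asymptotic convexity [O]. Lemma 2 uses the heavy-child decomposition from the theory of algorithms. Inequality (10) is a tree analogue of estimates of Bourgain and Brezis [BB]. Equation (12) is a form of Bishop's equation [Bi]. Section 4.3 adapts an argument of [ELP], and Section 4.4 adapts the renorming method of [En, P1].

## 2. Two lemmas

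Let $I$ be a finite set, $(V,\|\cdot\|_B)$ a finite-dimensional normed space, $A:\mathbb C^I\to V$ a linear map, and $1<p\le2$. Let $\Psi\ge0$ be a convex $C^1$ function on $\mathbb C^I\times V$ with $\Psi(z\mu,zg)=|z|^p\Psi(\mu,g)$ for $z\in\mathbb C$. Put $N(\mu,g)=\|\mu\|_1+\|g\|_B$, and define a norm on $V$ by
$$\|x\|^p=\min\{N(\mu,g)^p+\Psi(\mu,g):\ x=A\mu+g\}.$$
A minimizing pair is called *optimal* for $x$.

Fix a unit vector $x$, an optimal pair $(\mu,g)$ for it, and a norming functional $x^*$. Write $\Psi'$ for the real differential of $\Psi$ at $(\mu,g)$, and set
$$\phi=px^*,\qquad \lambda=pN(\mu,g)^{p-1},\qquad D(z)=\|z\|^p-1-\operatorname{Re}\phi(z-x)\ge0.$$
Define $u:I\to\mathbb C$ by
$$\lambda\operatorname{Re}\sum u\nu=\operatorname{Re}\phi(A\nu)-\Psi'(\nu,0)\qquad(\nu\in\mathbb C^I).\tag{2}$$

**Lemma 1.** *We have $\|u\|_\infty\le1$. If $(\nu,h)$ is optimal for $z$, then*
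$$D(z)\ge\lambda\Big(\|\nu\|_1-\operatorname{Re}\sum u\nu\Big)+\Big(\Psi(\nu,h)-\Psi(\mu,g)-\Psi'(\nu-\mu,h-g)\Big).$$
*Both terms on the right are nonnegative.*

*Proof.* Since $D\ge0$, the functional $(\nu,h)\mapsto\operatorname{Re}\phi(A\nu+h)$ is a subgradient of $N^p+\Psi$ at $(\mu,g)$. As $\Psi$ is differentiable,
$$L(\nu,h)=\operatorname{Re}\phi(A\nu+h)-\Psi'(\nu,h)$$
is a subgradient of $N^p$ there. Hence $L\le\lambda N$, with equality at $(\mu,g)$. This gives $\|u\|_\infty\le1$. By convexity of $s\mapsto s^p$,
$$N(\nu,h)^p-N(\mu,g)^p-L(\nu-\mu,h-g)\ge\lambda N(\nu,h)-L(\nu,h)\ge\lambda\|\nu\|_1-L(\nu,0).$$
Adding the terms involving $\Psi$ proves the inequality. ∎

For a finitely supported function $\mu$ on a tree with root $o$, put
$$S\mu(v)=\sum_{w\succeq v}\mu(w),$$
where the sum is over $v$ and all its descendants.

**Lemma 2.** *Let $\nu\ge0$ be finitely supported, $\sigma=S\nu$, and $1<p\le2$. At each nonterminal vertex $v$ choose a child maximizing $\sigma$. Call it heavy and the other children light. If $\ell_v$ is the sum of $\sigma$ over the light children of $v$, then*
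$$\sum_v\ell_v^p\le\frac{\|\nu\|_1^p}{p-1}.$$

*Proof.* Let $r\le\sigma(v)$ be the sum of $\sigma$ over all children of $v$. The heavy child has value $r-\ell_v$. By concavity of $s\mapsto s^{p-1}$,
$$\sum_{w\text{ child of }v}\sigma(w)^p\le r(r-\ell_v)^{p-1}\le r^p-(p-1)r^{p-1}\ell_v\le\sigma(v)^p-(p-1)\ell_v^p.$$
Sum over $v$ and telescope. ∎

## 3. Proofs of Theorems A and B

### 3.1. The construction

In this section $p=4/3$, so the conjugate exponent is $4$. For $n\ge1$, fix numbers $0<t_n\le1$ and $k_n>0$ and integers $M_n\ge2$ such that
$$\sum k_n<\infty,\qquad \sum(k_n/t_n)^4<\infty,\qquad \sum t_n/M_n<\infty.\tag{3}$$
Constants implicit in $\lesssim$ depend only on these sums.

Let $T$ be the tree of finite words $\omega_1\cdots\omega_n$, $n\ge0$, in which $\omega_j$ is an $M_j$-th root of unity. If $v$ has length $n-1$, write $t_v,k_v,M_v$ for $t_n,k_n,M_n$. The children of $v$ are the $M_v$ words $v\omega$.

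Let $V$ be the vector space with basis $e_*$ and $(e_v)_{v\in T}$. Put $t_*=1$ and
$$\|g\|_B=\Big(\sum_{v\in T\cup\{*\}}|t_vg_v|^p\Big)^{1/p}.$$
Define path vectors by
$$x_o=e_*,\qquad x_{v\omega}=x_v+\omega e_v.$$
For finitely supported $\mu$, let $A\mu=\sum_w\mu(w)x_w$. Its coordinates are
$$(A\mu)_*=S\mu(o),\qquad (A\mu)_v=\sum_\omega\omega\,S\mu(v\omega).\tag{4}$$
Set
$$\Psi(\mu,g)=\|g\|_B^p+\sum_{v,\omega}k_v|S\mu(v\omega)|^p,$$
$$\|x\|^p=\inf\{(\|\mu\|_1+\|g\|_B)^p+\Psi(\mu,g):\ x=A\mu+g\}.$$
The sum of $|S\mu|$ over any one level is at most $\|\mu\|_1$. Hence $\Psi(\mu,g)\lesssim(\|\mu\|_1+\|g\|_B)^p$, and
$$\|A\mu+g\|\lesssim\|\mu\|_1+\|g\|_B.\tag{5}$$
All coordinates of the path vectors have modulus at most one. So the coordinate functionals are continuous, and $\|\cdot\|$ is a norm. Let $X$ be the completion of $V$.

### 3.2. The convexity estimate

**Proposition 3.** *For a set $J$ of positive integers, put*
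$$K=\sup_{n\in J}\frac{t_n^2M_n^{1/3}}{k_n},\qquad \tau=\sup_{n\notin J}t_n,$$
*with $\sup\emptyset=0$, and suppose $K<\infty$. If $\|x\|=1$, $\|y\|\le1$ and $\Delta=\int\|x+\zeta y\|^p-1$, then*
$$\|y\|\lesssim\sqrt{(1+K)\Delta}+\tau.$$

*Proof.* We make two reductions. First, restrict $\mu$ to words of length at most $d$, and restrict $V$ to the span of $e_*$ and the $e_v$ with $v$ of length less than $d$. As $d\to\infty$, the resulting norms decrease to $\|\cdot\|$ on $V$. It suffices to prove the estimate for these finite-dimensional norms, uniformly in $d$.

Second, it suffices to prove it with the integral replaced by the average $\mathbb E$ over the cube roots of unity. Indeed, after a suitable rotation of $y$, this average is at most the integral.

Use the notation of Lemma 1. Since $\Psi\lesssim N^p$, we have $\lambda\gtrsim1$. Let $(\mu_\zeta,g_\zeta)$ be optimal for $x+\zeta y$, so that $N(\mu_\zeta,g_\zeta)\le2$. Put
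$$\alpha=\mathbb E\,\bar\zeta\mu_\zeta,\qquad \beta=\mathbb E\,\zeta\mu_\zeta,\qquad \sigma=S\Big(|\mu|+\sum_{\zeta^3=1}|\mu_\zeta|\Big).$$
Then $|S\beta|\le\sigma$ and $\sigma(o)\le7$.

**Step 1: consequences of Lemma 1.** The real Hessian of $|z|^p$ is at least $p(p-1)|z|^{p-2}$ times the identity. Therefore
$$|a|^p-|b|^p-p|b|^{p-2}\operatorname{Re}\bar b(a-b)\ge\tfrac{p(p-1)}2|a-b|^2(|a|+|b|)^{p-2}.$$
We also use Hölder's inequality in the form
$$\Big(\sum|a_i|^p\Big)^{2/p}\le\Big(\sum|a_i|^2r_i^{p-2}\Big)\Big(\sum r_i^p\Big)^{(2-p)/p}.\tag{6}$$
Whenever a weight vanishes below, so does its numerator, and the term is read as zero.

Since $\mathbb E D(x+\zeta y)=\Delta$, Lemma 1 and these two inequalities give
$$\mathbb E\Big(\|\mu_\zeta\|_1-\operatorname{Re}\sum u\mu_\zeta\Big)\lesssim\Delta,\qquad \mathbb E\|g_\zeta-g\|_B^2\lesssim\Delta,$$
$$\mathbb E\sum_{v,\omega}k_v|S(\mu_\zeta-\mu)(v\omega)|^2\sigma(v\omega)^{p-2}\lesssim\Delta.$$
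Because $\mathbb E\zeta=\mathbb E\zeta^2=0$, we have
$$y-A\alpha=\mathbb E\bar\zeta(g_\zeta-g),\qquad A\beta=-\mathbb E\zeta(g_\zeta-g),\qquad \beta=\mathbb E\zeta(\mu_\zeta-\mu).$$
Writing $q_v=\sum_\omega|S\beta(v\omega)|^2\sigma(v\omega)^{p-2}$, we conclude that
$$\|y-A\alpha\|_B+\|A\beta\|_B\lesssim\sqrt\Delta,\qquad \sum_vk_vq_v\lesssim\Delta.\tag{7}$$

If $|\theta|=1$ and $|a|\le1$, then
$$|\theta-\bar a^2\bar\theta|^2\le4|\theta-\bar a|^2\le8(1-\operatorname{Re}a\theta).$$
Thus $|z-\bar a^2\bar z|^2\le8|z|(|z|-\operatorname{Re}az)$ for every $z\in\mathbb C$. By Cauchy–Schwarz,
$$\|\alpha-\bar u^2\bar\beta\|_1\le\mathbb E\|\mu_\zeta-\bar u^2\bar\mu_\zeta\|_1\lesssim\sqrt\Delta.$$
With $h=\bar u^2$, (5) and (7) now yield
$$\|y\|\lesssim\sqrt\Delta+\|A(h\bar\beta)\|.\tag{8}$$

**Step 2: the multiplier $h$ varies slowly.** Apply (2) to complex multiples of $\nu=\delta_{v\omega}-\delta_v$. Here $A\nu=\omega e_v$ and $S\nu=\delta_{v\omega}$, so
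$$\lambda|u(v\omega)-u(v)|\le|\phi(e_v)|+pk_v|S\mu(v\omega)|^{1/3}.$$
By (5) and duality, $\sum_v|\phi(e_v)/t_v|^4\lesssim1$. Since $\|\mu\|_1\le1$, we also have
$$\sum_{v,\omega}(k_v/t_v)^4|S\mu(v\omega)|^{4/3}\le\sum_n(k_n/t_n)^4.$$
As $|u|\le1$, the numbers $\operatorname{osc}_v h=\max_\omega|h(v\omega)-h(v)|$ therefore satisfy
$$\sum_v(\operatorname{osc}_v h/t_v)^4\lesssim1.$$

Expanding each $h(w)x_w$ as a telescoping sum along the path from $o$ to $w$ gives
$$A(h\bar\beta)=\overline{S\beta(o)}\,h(o)e_*+\sum_{v,\omega}\overline{S\beta(v\omega)}\Big[(h(v\omega)-h(v))x_{v\omega}+h(v)\omega e_v\Big].$$
Let $s_v=\sum_\omega|S\beta(v\omega)|$ and $s=\sum s_ve_v$. By (4) and (7), $|S\beta(o)|\lesssim\sqrt\Delta$. Hence (5) and Hölder's inequality give
$$\|A(h\bar\beta)\|\lesssim\sqrt\Delta+\sum_vs_v\operatorname{osc}_v h+\|s\|_B\lesssim\sqrt\Delta+\|s\|_B.$$

**Step 3: heavy and light children.** Apply Lemma 2 to $\sigma$, so that $\sum\ell_v^p\lesssim1$. Let $b_v\le\ell_v$ be the sum of $|S\beta|$ over the light children of $v$, and let $b=\sum b_ve_v$. By (4), the value of $|S\beta|$ at the heavy child is at most $|(A\beta)_v|+b_v$. Therefore
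$$\|s\|_B\le\|A\beta\|_B+2\|b\|_B.$$

Write $v\in T_J$ if $v$ has length $n-1$ with $n\in J$. Then
$$\sum_{v\notin T_J}(t_vb_v)^p\le\tau^p\sum_v\ell_v^p\lesssim\tau^p.$$
For every $v$, Cauchy–Schwarz and concavity give
$$b_v^2\le q_v\sum_{v\omega\text{ light}}\sigma(v\omega)^{2-p}\le q_vM_v^{1/3}\ell_v^{2-p}.$$
By (7),
$$\sum_{v\in T_J}(t_vb_v)^2\ell_v^{p-2}\le K\sum_vk_vq_v\lesssim K\Delta.$$
Applying (6) with weights $\ell_v$, we obtain $\|b\|_B\lesssim\tau+\sqrt{K\Delta}$. Together with (7), (8) and Step 2, this proves the proposition. ∎

### 3.3. The martingale

For $(\zeta_n)\in\mathbb T^{\mathbb N}$, let $\omega_n$ be the $M_n$-th root of unity nearest to $\zeta_n$, with a fixed rule for ties. Put $v_0=o$, $v_n=\omega_1\cdots\omega_n$, and
$$F_n=e_*+\sum_{j=1}^n\zeta_je_{v_{j-1}}.$$
This is an analytic martingale. It is uniformly bounded by (3) and (5), because
$$\|F_n-x_{v_n}\|_B\le\pi\sum_jt_j/M_j.$$

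We claim that at every point of $\mathbb T^{\mathbb N}$ and for all $a<b$,
$$\|F_b-F_a\|\ge\min(1,\Sigma^{1/p}),\qquad\text{where }\Sigma=\sum_{a<j\le b}t_j^p.\tag{9}$$
Define a functional by $\psi(e_{v_{j-1}})=\bar\zeta_jt_j^p/\Sigma$ for $a<j\le b$, and let it vanish on all other basis vectors. Then $|\psi(x_w)|\le1$ for all $w$. Hölder's inequality gives $|\psi(g)|\le\Sigma^{-1/p}\|g\|_B$. Thus $\|\psi\|\le\max(1,\Sigma^{-1/p})$. Since $\psi(F_b-F_a)=1$, (9) follows.

**Proof of Theorem A.** Take
$$t_n=n^{-3/4},\qquad k_n=n^{-7/6},\qquad M_n=2n.$$
Condition (3) holds, since $(k_n/t_n)^4=n^{-5/3}$. Take $J$ to be all positive integers, so that $K=2^{1/3}$ and $\tau=0$. Proposition 3 and Jensen's inequality give
$$\int\|x+\zeta y\|^2\ge1+c\|y\|^2\qquad(\|x\|=1,\ \|y\|\le1).$$
The function $r\mapsto\int\|x+r\zeta y\|^2$ is even and convex, hence nondecreasing for $r\ge0$. It is also at least $r^2\|y\|^2$. These two facts extend the inequality, with a smaller $c$, to $1\le\|y\|\le2$ and to $\|y\|\ge2$ respectively. Homogeneity gives the stated estimate.

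On the other hand, $\sum t_n^p=\sum1/n=\infty$. By (9), the bounded analytic martingale $(F_n)$ diverges everywhere. By Edgar's theorem, $X$ fails the ARNP. ∎

**Proof of Theorem B.** Take $M_n=2^n$ and $k_n=2^{-n}t_n$, so that (3) holds. Given $\varepsilon\in(0,1]$, choose a finite set $J$ so large that the term involving $\tau$ in Proposition 3 is at most $\varepsilon/2$. Then $K<\infty$, and $\|y\|=\varepsilon$ forces a positive lower bound on $\Delta$. Thus $X$ is uniformly PL-convex. By (9), $\|F_n-F_{n-1}\|\ge t_n$.

An equivalent $q$-uniformly PL-convex quasi-norm $|\cdot|$ would satisfy $|x|^q+c|y|^q\le\int|x+\zeta y|^q$. Summing along the martingale would give
$$c\sum_n\mathbb E|F_n-F_{n-1}|^q\le\sup_n\mathbb E|F_n|^q<\infty.$$
Then $\sum t_n^q<\infty$, which is false for $t_n=1/\log(n+2)$. ∎

## 4. Proof of Theorem C

Implicit constants in this section are absolute.

### 4.1. The space and the obstruction to renorming

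Now let $T$ be the tree of finite words in $\mathbb N$, and let $(\omega_j)$ be a dense sequence in $\mathbb T$. For $\mu\in c_{00}(T)$, put
$$R\mu(v)=\sum_j\omega_jS\mu(vj).$$
Apply Lemma 2 with $\nu=|\mu|$ and $p=2$. If $v^*$ is the heavy child of $v$, then $|R\mu(v)|\le|S\mu(v^*)|+\ell_v$. Consequently
$$\|R\mu\|_2\le\|S\mu\|_2+\|\mu\|_1.\tag{10}$$

Let $Y$ and $Z$ be the completions of $c_{00}(T)\oplus c_{00}(T)$ and $c_{00}(T)$ under
$$\|(z,h)\|_Y=\inf_\mu\big(\|\mu\|_1+\|z-S\mu\|_2+\|h-R\mu\|_2\big),$$
$$\|z\|_Z^2=\inf\{(\|\mu\|_1+\|g\|_2)^2+\|g\|_2^2:\ z=S\mu+g\}.$$
The infima are over finitely supported functions. Both $\|(z,h)\|_Y$ and $\|z\|_Z$ dominate $\|z\|_\infty$. By (10), $\|(0,h)\|_Y=\|h\|_2$. Thus both are norms, and the closure $H$ of $0\oplus c_{00}(T)$ in $Y$ is isometrically a Hilbert space. Moreover,
$$\inf_h\|(z,h)\|_Y\le\|z\|_Z\le\sqrt2\inf_h\|(z,h)\|_Y,$$
so $Y/H$ is isomorphic to $Z$.

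The vectors $y_v=(S\delta_v,R\delta_v)$ have norm one and satisfy
$$y_{vj}=y_v+(\delta_{vj},0)+\omega_j(0,\delta_v).$$
Since $\|(z,0)\|_Y\le\|z\|_2$, the sequence $(\delta_{vj},0)_j$ is weakly null. Hence for every $\zeta\in\mathbb T$, the vector $y_v+\zeta(0,\delta_v)$ is the weak limit of a subsequence of $(y_{vj})_j$.

Let $|\cdot|$ be any equivalent norm, and put $M=\sup_v|y_v|$. Norms are weakly lower semicontinuous, so
$$|y_v+\zeta(0,\delta_v)|\le M\qquad(v\in T,\ \zeta\in\mathbb T).$$
By convexity this also holds for $|\zeta|\le1$. We can choose $|y_v|$ arbitrarily close to $M$, while $|(0,\delta_v)|$ stays bounded below. So $|\cdot|$ is not uniformly PL-convex. This proves part 1.

### 4.2. The quotient is Hardy convex

Part 2 follows from the next proposition.

**Proposition 4.** *There is $c>0$ such that every $Z$-valued analytic polynomial satisfies*
$$\|f(0)\|^2+c\int\|f-f(0)\|^2\le\int\|f\|^2.$$

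*Proof.* As in Proposition 3, it suffices to work on a finite subtree $I$ containing the root, with constants independent of $I$.

For $w:I\to\mathbb C$, put $dw(v)=w(v)-w(v^-)$. Here $v^-$ is the parent of $v$, and all functions are taken to vanish at a fictitious parent of $o$. Identify $w$ with the functional $\langle w,z\rangle=\sum_v dw(v)z(v)$. Every functional arises in this way, and $\langle w,S\mu\rangle=\sum w\mu$. The dual norm satisfies
$$\|w\|_\infty\le\|w\|_*,\qquad \|dw\|_2\le\sqrt2\|w\|_*.$$

The case $f(0)=0$ is trivial, so assume that $x=f(0)$ has norm one. Apply Lemma 1 with $p=2$, $A=S$ and $\Psi(\mu,g)=\|g\|_2^2$. Here $\lambda\ge\sqrt2$ and $\lambda u=\phi$, so $\|du\|_2\le2$. If $(\nu,g')$ is optimal for $z$, the lemma gives
$$\|\nu\|_1-\operatorname{Re}\sum u\nu+\|g'-g\|_2^2\le D(z).$$
Write $z-g=S\nu+(g'-g)$ and use $\|\nu\|_1\le\|z\|$. For every $w$ we obtain
$$\operatorname{Re}\langle w,z-g\rangle\le D(z)+\|z\|\,(\|u+w\|_\infty-1)_++\sqrt{D(z)}\,\|dw\|_2.\tag{11}$$

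Put $\Delta=\int D(f)=\int\|f\|^2-1$ and $r=\|f-x\|$. We must show that $\int r^2\lesssim\Delta$. This is clear if $\Delta\ge1$, so assume $\Delta\le1$. On the set $\{r>3\}$ we have
$$D(f)\ge(\|f\|-1)^2\ge r^2/9.$$
It remains to bound $Q=\int r_0^2$, where $r_0=r\mathbf 1_{\{r\le3\}}$.

Choose measurably functionals $\psi_0(\zeta)$ with $\|\psi_0\|_*=r_0$ and $\langle\psi_0,f-x\rangle=r_0^2$. For an absolute constant $0<\eta\le1/12$ to be fixed below, set
$$\psi=\eta\Big(\psi_0-\int\psi_0\Big),\qquad \rho=\eta(r_0+\sqrt Q),\qquad \varepsilon=\|\rho\|_{L^2}.$$
Then $\int\psi=0$, $\|\psi\|_*\le\rho\le1/2$, and $\varepsilon\le2\eta\sqrt Q$. Write $\psi_v(\zeta)$ for the value of $\psi(\zeta)$ at the vertex $v$.

We now correct $\psi$ by an analytic function. Let $\tilde a$ denote the conjugate function of $a$. For each $v$, solve
$$a_v=\operatorname{Re}\big(\overline{u(v)}\,\psi_v\,e^{i\tilde a_v}\big)\tag{12}$$
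in real $L^2(\mathbb T)$. The right side is a $\frac12$-Lipschitz function of $a_v$, so there is a unique solution. It satisfies $|a_v|\le\rho$. Since $\int\psi_v=0$, its mean $m_v$ satisfies
$$|m_v|\le\int|\psi_v|\,|e^{i\tilde a_v}-1|\le\varepsilon^2.$$
Put
$$h_v=a_v-m_v+i\tilde a_v,\qquad w_v=\psi_v+u(v)(e^{-h_v}-1).$$
The function $h_v$ belongs to $H^2$, vanishes at $0$, and has $|\operatorname{Re}h_v|\le1$. So $w_v-\psi_v$ belongs to $H^\infty$ and vanishes at $0$. Regard $w(\zeta)=(w_v(\zeta))_v$ as a functional. Since $f$ is analytic and $\int\psi=0$,
$$\int\langle w,f-g\rangle=\int\langle\psi,f-x\rangle=\eta Q.\tag{13}$$

By (12),
$$|\psi_v+u(v)e^{-a_v-i\tilde a_v}|^2\le\rho^2+2a_ve^{-a_v}+e^{-2a_v}\le1+C\rho^2.$$
The factor $e^{m_v}$ contributes an error $O(\varepsilon^2)$. Hence, almost everywhere,
$$(\|u+w\|_\infty-1)_+\lesssim\rho^2+\varepsilon^2.\tag{14}$$

Subtracting the equations (12) at $v$ and $v^-$ gives
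$$\|a_v-a_{v^-}\|_{L^2}\le\varepsilon|du(v)|+\|\psi_v-\psi_{v^-}\|_{L^2}+\tfrac12\|a_v-a_{v^-}\|_{L^2}.$$
The linear map $a_v\mapsto h_v$ is bounded on $L^2$, and $e^{-z}$ is Lipschitz on the strip $|\operatorname{Re}z|\le1$. In particular $\|e^{-h_v}-1\|_{L^2}\lesssim\varepsilon$. It follows that
$$\|w_v-w_{v^-}\|_{L^2}\lesssim\varepsilon|du(v)|+\|\psi_v-\psi_{v^-}\|_{L^2}.$$
Squaring and summing over $v$, we get
$$\int\|dw\|_2^2\lesssim\varepsilon^2\|du\|_2^2+\int\|d\psi\|_2^2\lesssim\varepsilon^2.\tag{15}$$

Finally, $\int\|f\|\le\sqrt2$, and $\|f\|\le4$ wherever $r_0\ne0$. Thus $\int\|f\|(\rho^2+\varepsilon^2)\lesssim\eta^2Q$. Integrate (11) with $z=f(\zeta)$ and $w=w(\zeta)$, and use (13)–(15). This gives
$$\eta Q\le\Delta+C\eta^2Q+C\eta\sqrt{Q\Delta}\le2\Delta+C'\eta^2Q,$$
where $C'$ does not depend on $\eta$. Choosing $\eta\le1/(2C')$ yields $Q\lesssim\Delta$. ∎

### 4.3. A martingale inequality in $Y$

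By a *Hardy martingale* we mean a finite square-integrable martingale $F_0,\dots,F_N$ for the coordinate filtration of $\mathbb T^N$, such that $F_0$ is constant and $F_n-F_{n-1}$ has only strictly positive frequencies in $\zeta_n$. Fejér means approximate it in $L^2$ by Hardy martingales consisting of trigonometric polynomials.

**Proposition 5.** *There is $C_0$ such that every $Y$-valued Hardy martingale satisfies*
$$\sum_{i=1}^j\|F_{b_i}-F_{a_i}\|_{L^2}^2\le C_0k^2\|F_N\|_{L^2}^2\tag{16}$$
*whenever $k\ge1$, $j\le2^k$ and $0\le a_1\le b_1\le a_2\le\dots\le b_j\le N$.*

*Proof.* First let $F$ be a polynomial Hardy martingale in $Z$, and let $a<b$. For sufficiently rapidly increasing positive integers $m_{a+1},\dots,m_b$, the function
$$z\mapsto F_b(\zeta_1,\dots,\zeta_a,z^{m_{a+1}}\zeta_{a+1},\dots,z^{m_b}\zeta_b)$$
is an analytic polynomial with constant term $F_a$. Apply Proposition 4 and integrate in $\zeta$ to get
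$$\|F_a\|_{L^2}^2+c\|F_b-F_a\|_{L^2}^2\le\|F_b\|_{L^2}^2.\tag{17}$$
By approximation, (17) holds for all Hardy martingales in $Z$.

Now let $F$ take values in $Y$. For times $n_0\le\dots\le n_j$, put $D_i=F_{n_i}-F_{n_{i-1}}$. Let $\gamma_j$ be the best constant in
$$\Big(\sum_{i\le j}\|D_i\|_{L^2}^2\Big)^{1/2}\le\gamma_j\|F_N\|_{L^2}.$$
Clearly $\gamma_1\le2$, and $\gamma_j$ is nondecreasing in $j$.

Consider $2j$ such increments, and let $\pi:Y\to Y/H$ be the quotient map. It induces a quotient map between the Bochner $L^2$ spaces. Lift $\pi D_i$ to a function measurable at time $n_i$, and subtract its conditional expectation at time $n_{i-1}$. This gives martingale differences $G_i$ with
$$\pi G_i=\pi D_i,\qquad \|G_i\|_{L^2}\le4\|\pi D_i\|_{L^2}.$$
By (17), $\Gamma=(\sum_i\|G_i\|_{L^2}^2)^{1/2}\lesssim\|F_N\|_{L^2}$.

The martingale differences $D_i-G_i$ take values in the Hilbert space $H$, so they are orthogonal. Therefore
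$$\begin{aligned}\Big(\sum_{i\le2j}\|D_i\|_{L^2}^2\Big)^{1/2}&\le\Gamma+\Big(\sum_{l\le j}\|D_{2l-1}+D_{2l}-G_{2l-1}-G_{2l}\|_{L^2}^2\Big)^{1/2}\\&\le\gamma_j\|F_N\|_{L^2}+(1+\sqrt2)\Gamma.\end{aligned}$$
Thus $\gamma_{2j}\le\gamma_j+C$, and $\gamma_{2^{k+1}}\lesssim k$. The intervals in (16), together with the gaps between them, form at most $2^{k+1}$ consecutive intervals. This proves (16). ∎

### 4.4. The quasi-norm and the super-ARNP

For polynomial martingales, (16) involves only finite-dimensional subspaces. So it holds in every Banach space $E$ finitely representable in $Y$. We construct the required quasi-norm on each such $E$, and then deduce that $E$ has the ARNP.

Let $c_k=1/(2C_0k^2)$. For $0\le j\le2^k$, define
$$P_{k,j}(x)=\inf\Big\{\|F_N\|_{L^2}^2-c_k\sum_{i=1}^j\|F_{b_i}-F_{a_i}\|_{L^2}^2\Big\}.$$
The infimum is over Hardy martingales of any length with $F_0=x$, and over all choices of $j$ marked intervals as in (16). By (16), and by considering constant martingales,
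$$\tfrac12\|x\|^2\le P_{k,j}(x)\le\|x\|^2.$$
Also $P_{k,j}(zx)=|z|^2P_{k,j}(x)$. Only martingales with $\|F_N\|_{L^2}^2\le2\|x\|^2$ matter in the infimum. Translating them shows that the functions $P_{k,j}$ are Lipschitz on bounded sets, uniformly in $k$ and $j$.

Let $f$ be an analytic polynomial, and put $\varepsilon=\|f-f(0)\|_{L^2}$. For $j<2^k$ we claim that
$$P_{k,j}(f(0))\le\int P_{k,j}(f),\qquad P_{k,j+1}(f(0))+c_k\varepsilon^2\le\int P_{k,j}(f).\tag{18}$$
Partition $\mathbb T$ into finitely many short arcs, with a point $\xi_l$ in the $l$-th arc. Choose a nearly optimal martingale $F^l$ for $P_{k,j}(f(\xi_l))$. By inserting zero increments, arrange that all the $F^l$ have the same length and the same marked intervals. Define a Hardy martingale by $F_0=f(0)$ and
$$F_{n+1}=f(\zeta_1)+F_n^l(\zeta_2,\dots,\zeta_{n+1})-f(\xi_l)\qquad\text{for }\zeta_1\text{ in the }l\text{-th arc}.$$
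Use the shifted marked intervals, first without and then with the additional interval $[0,1]$. Letting the mesh and the optimization errors tend to zero gives the two inequalities in (18).

Set
$$P_k=2^{-k}\sum_{j=0}^{2^k-1}P_{k,j},\qquad P=\sum_{k\ge1}k^{-2}P_k.$$
Then $\frac12\|x\|^2\le P(x)\le2\|x\|^2$. So $\sqrt P$ is an equivalent quasi-norm, and it is uniformly continuous on bounded sets. Averaging (18) over $j$ gives
$$\int P_k(f)-P_k(f(0))\ge\max\{0,\ c_k\varepsilon^2-2^{-k}\|f(0)\|^2\}.$$
Suppose $\|f\|_{L^2}\le1$ and $\varepsilon>0$, so that $\varepsilon\le2$. There is $k\lesssim\log(4/\varepsilon)$ with $2^{-k}\le c_k\varepsilon^2/2$. Hence, for every $q>2$,
$$\int P(f)-P(f(0))\ge\frac{c\,\varepsilon^2}{\log^4(4/\varepsilon)}\ge c(q)\,\varepsilon^q.\tag{19}$$
Normalize $\|f\|_{L^2}=1$, and put $\Pi=\int P(f)\in[\frac12,2]$. Then
$$P(f(0))^{q/2}\le\Pi^{q/2-1}P(f(0))\le\Pi^{q/2}-c'(q)\,\varepsilon^q.$$
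So $\sqrt P$ satisfies (1) for every $q>2$.

It remains to deduce the ARNP. The argument is standard. Let $f$ be an $E$-valued holomorphic function on the disc with $\|f\|\le1$. Put $f_r(\zeta)=f(r\zeta)$ and $\Lambda(r)=\int P(f_r)$. By approximation, (19) applies to functions holomorphic near the closed disc.

For $0<r<s<1$ and $\zeta\in\mathbb T$, apply (19) with $q=4$ to $z\mapsto f(s\varphi(z))$, where $\varphi$ is a disc automorphism with $\varphi(0)=r\zeta/s$. Integrate in $\zeta$ and use Jensen's inequality twice. With $\mathcal P$ denoting the Poisson kernel,
$$\Lambda(s)-\Lambda(r)\ge c\Big(\iint\|f(s\xi)-f(r\zeta)\|^2\,\mathcal P_{r/s}(\xi\bar\zeta)\Big)^2\ge c\,\|f_s-f_{r^2/s}\|_{L^2}^4.$$
Thus $\Lambda$ is nondecreasing, and it is bounded. Taking $r=\sqrt{st}$ for $t<s$ shows that $(f_s)$ is Cauchy in $L^2(E)$ as $s\to1$. Then $f$ is the Poisson integral of the limit, so it has radial limits almost everywhere.

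Every space finitely representable in $Y$ therefore has the ARNP. This proves part 3 and completes the proof of Theorem C. ∎

## References

- **[Bi]** E. Bishop, Differentiable manifolds in complex Euclidean space, *Duke Math. J.* 32 (1965).
- **[BB]** J. Bourgain and H. Brezis, On the equation div Y = f and application to control of phases, *J. Amer. Math. Soc.* 16 (2003).
- **[BuD]** A. V. Bukhvalov and A. A. Danilevich, Boundary properties of analytic and harmonic functions with values in Banach space, *Math. Notes* 31 (1982).
- **[DGT]** W. J. Davis, D. J. H. Garling and N. Tomczak-Jaegermann, The complex convexity of quasi-normed linear spaces, *J. Funct. Anal.* 55 (1984).
- **[Di]** S. J. Dilworth, Complex convexity and the geometry of Banach spaces, *Math. Proc. Cambridge Philos. Soc.* 99 (1986).
- **[Ed]** G. A. Edgar, Analytic martingale convergence, *J. Funct. Anal.* 69 (1986).
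- **[En]** P. Enflo, Banach spaces which can be given an equivalent uniformly convex norm, *Israel J. Math.* 13 (1972).
- **[ELP]** P. Enflo, J. Lindenstrauss and G. Pisier, On the "three space problem", *Math. Scand.* 36 (1975).
- **[HP]** U. Haagerup and G. Pisier, Factorization of analytic functions with values in non-commutative $L_1$-spaces and applications, *Canad. J. Math.* 41 (1989).
- **[LMS]** A. Lindenberger, P. F. X. Müller and M. Schmuckenschläger, Sharp complex convexity estimates, arXiv:1901.07926.
- **[M]** P. F. X. Müller, *Hardy Martingales*, Cambridge University Press, 2022.
- **[O]** OpenAI, Midpoint convexity from bounded tree potentials and path costs, preprint, September 2026, github.com/openai/math.
- **[P1]** G. Pisier, Martingales with values in uniformly convex spaces, *Israel J. Math.* 20 (1975).
- **[P2]** G. Pisier, *Martingales in Banach Spaces*, Cambridge University Press, 2016.
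- **[X]** Q. Xu, Convexités uniformes et inégalités de martingales, *Math. Ann.* 287 (1990).
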